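\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Park}{{\sf Park}}
\newcommand{\PNC}{\Park^{NC}_W(k)}
\newcommand{\symm}{\mathfrak{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Parking structures in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be an irreducible real reflection group with Coxeter number $h$, and let $k \geq 1$. Rhoades's Intermediate Conjecture identifies the $k$-$W$-noncrossing parking functions, as a $W \times \ZZ_{kh}$-set, with the fixed points of an equivariant self-map of degree $kh+1$ of the complex reflection representation. We study this statement over an algebraically closed field of any characteristic $p$. It is false when $p$ divides $kh$. We prove it whenever $p$ does not divide $kh$, apart from finitely many triples $(W,k,p)$ of exceptional type and the case $k=1$, $0<p<h$ of type A, which we leave open. The following hold without exception.
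\begin{itemize}
\item If $p \nmid kh$, the fixed locus of every equivariant system of parameters of degree $kh+1$ is an equivariant quotient of the noncrossing parking space, and the fibers count multiplicities.
\item If $q = kh+1$ is a prime power, the noncrossing parking space is the reflection representation over $\FF_q$, and rotation is scalar multiplication.
\item If $kh+1$ is prime and $W$ is crystallographic, this supplies the missing cyclic action on nonnesting parking functions.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The parking conjectures}
Let $W$ be a finite irreducible real reflection group of rank $n$, with Coxeter number $h$ and reflection representation $V$. Extending work of Armstrong, Reiner, and Rhoades \cite{ARR}, the paper \cite{Fuss} attaches two $W \times \ZZ_{kh}$-sets to each Fuss parameter $k \geq 1$. The set $\PNC$ consists of labeled multichains of noncrossing partitions. The set $V^{\Theta}$ consists of the fixed points of an equivariant map $\Theta: V \to V$ whose coordinates form a homogeneous system of parameters (hsop) of degree $kh+1$. The {\sf Intermediate Conjecture} asserts that, for some $\Theta$, all fixed points have multiplicity one and $V^{\Theta} \cong \PNC$. The {\sf Strong Conjecture} asks this of every $\Theta$, and the {\sf Weak Conjecture} asks only for the resulting character formula.

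The main results of \cite{Fuss} are the Intermediate Conjecture in types BCDI and the Weak Conjecture in type A. Rhoades \cite{Evidence} later proved the Intermediate Conjecture in type A, and showed in all types that if one $\Theta$ works then a generic one does. Douvropoulos and Josuat-Verg\`es \cite{DJV} established the $W$-character of $\PNC$ in every type. Stack \cite{Stack} extended the theory to well-generated complex groups, and Stack and Williams \cite{SW} classified the degrees of equivariant hsops. In these works the ground field is $\CC$.

\subsection{Parking functions over a finite field}
For a Weyl group with root lattice $Q$ there is a third, nonnesting, parking space in \cite{Fuss}. It is isomorphic to $Q/(kh+1)Q$, and \cite[Problem 10.2]{Fuss} asks for a compatible action of $\ZZ_{kh}$ on it. This gives a reason to change the field. When $q = kh+1$ is prime, $Q/qQ$ is itself a locus $V^{\Theta}$: take $V$ in characteristic $q$ and let $\Theta$ be the Frobenius map.

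For example, there are $14$ multisets of four elements of $\FF_5$ with sum zero. Their orbits under $\FF_5^{\times}$ are represented by
\[
0000, \quad 1234, \quad 0014, \quad 0113, \quad 1144, \quad 1112
\]
and have sizes $1,1,2,4,2,4$. The rotation orbits of noncrossing partitions of $\{1,2,3,4\}$ have the same sizes, and the multiplicities in the multisets are their block sizes. The analogy between Frobenius powers and parking spaces was pointed out, for the groups $GL_n(\FF_q)$, by Lewis, Reiner, and Stanton \cite{LRS}.

\subsection{Results}
We work over an algebraically closed field of characteristic $p \geq 0$, where a condition such as $p \nmid kh$ always allows $p = 0$. The Intermediate Conjecture can hold only if $p \nmid kh$. Table~\ref{status} shows where we prove this condition sufficient. For $k \geq 2$ only finitely many triples $(W,k,p)$ are left open. We also describe $V^{\Theta}$ for every hsop, and solve the nonnesting problem whenever $kh+1$ is prime.

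\begin{table}[h]
\caption{Cases of the Intermediate Conjecture proved here, given that $p \nmid kh$.}
\label{status}
\begin{tabular}{|l|l|}
\hline
Type & Range \\ \hline
B$_n$/C$_n$, D$_n$, I$_2(m)$, F$_4$, H$_4$ & all $k$ and $p$ \\ \hline
A$_n$ & $k \geq 2$, or $p \nmid |W|$ \\ \hline
E$_6$, E$_7$, E$_8$, H$_3$ & $k \geq |W|$, or $p \nmid |W|$ \\ \hline
\end{tabular}
\end{table}

\subsection{The idea of the proof}
We first write down one hsop which works whenever $p \nmid k|W|$. It is a power of the Euler field for the multiplication attached to Saito's structure on $V/W$ (see \cite{Saito, HM}), although no knowledge of that theory is needed. Over $\CC$, its fixed points are labeled by parking functions through Bessis's trivialization theorem \cite{Bessis}. The idea of approaching the parking conjectures through Bessis's geometry is due to Gordon and Ripoll; see the account by Douvropoulos \cite{DouReport}. This labeling counts the parking functions fixed by each subgroup, and those counts survive reduction modulo $p$. What remains is to find an hsop with simple fixed points when $p$ divides $|W|$. There our argument for the explicit hsop breaks down, and we control a generic hsop by bounding the ranks of evaluation maps.

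\subsection{Organization}
{\bf Section 2} contains background, and {\bf Section 3} states the theorems. The explicit hsop is studied in {\bf Section 4} and arbitrary hsops in {\bf Section 5}. Primes dividing $|W|$ are treated in {\bf Section 6} outside type A and in {\bf Section 7} for type A. {\bf Section 8} concerns finite fields and nonnesting parking functions. {\bf Section 9} lists what remains open.

\section{Background}

\subsection{Notation}
Fix a Coxeter element $c \in W$ and put
\[
q = kh+1, \qquad \omega = e^{2\pi i/kh}, \qquad \zeta = \omega^{-k}, \qquad G = W \times \ZZ_{kh}.
\]
The generator $g$ of $\ZZ_{kh}$ acts on the complex reflection representation $V_{\CC}$ by the scalar $\omega$. We use the following classical facts (see \cite[Chapter 3]{Humphreys}). The degrees of $W$ satisfy $d_1 \leq \dots \leq d_{n-1} < d_n = h$, and there are $nh/2$ reflections. The element $c$ fixes no nonzero vector, and its $\zeta$-eigenspace is a line contained in no reflecting hyperplane.

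\subsection{$k$-$W$-noncrossing parking functions}
Let $\ell_T(w) = \operatorname{codim} V_{\CC}^w$ be reflection length, and let $W(w)$ be the pointwise stabilizer of $V_{\CC}^w$, a parabolic subgroup. Let $NC_k(W)$ be the set of tuples $(w_0, \dots, w_k)$ with $w_0 \cdots w_k = c$ and $\sum \ell_T(w_j) = n$. Partial products identify these with $k$-multichains of noncrossing partitions.

In this language the definition of \cite[Section 3.1]{Fuss} reads as follows. A {\sf $k$-$W$-noncrossing parking function} $[w; w_0, \dots, w_k]$ is an element of $NC_k(W)$ together with a coset $wW(w_0)$. The group $W$ acts on the set $\PNC$ of these by left multiplication of cosets, and
\begin{equation}
\label{rotation}
g.[w; w_0, \dots, w_k] = [wa^{-1};\, a w_0 a^{-1}, a, w_1, \dots, w_{k-1}], \qquad a = c w_k c^{-1}.
\end{equation}

\subsection{Reduction modulo $p$}
Let $K$ be algebraically closed of characteristic $p \nmid h$. Fix a homomorphism from the ring of algebraic integers to $K$, and let $\OOO \subset \CC$ be the localization at its kernel. We use it to identify the roots of unity of order not divisible by $p$ in $\CC$ and in $K$.

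If $W$ is a Weyl group, take crystallographic simple roots. Otherwise scale the simple roots so that the two Cartan numbers on an edge labeled $m$ are $-1$ and $-4\cos^2(\pi/m)$. In both cases the Cartan matrix has entries in $\ZZ[\omega]$. Its nonzero off-diagonal entries are units of $\OOO$, as is its determinant $\det(1-c)$. Let $L$ be the $\OOO$-span of the simple roots and put
\[
V = L \otimes_{\OOO} K.
\]
The inner product, scaled so that some root has squared length $2$, induces a nondegenerate invariant form $\langle\, , \rangle$ on $V$.

\begin{lemma}
\label{reduction}
The stabilizer $W_v$ of every $v \in V$ is parabolic. If $\mu$ is a finite group of scalars of order not divisible by $p$, then $\dim V^H = \dim V_{\CC}^H$ for every subgroup $H \leq W \times \mu$.
\end{lemma}

\begin{proof}
Since the Cartan matrix is invertible over $\OOO$, we have $V^{\Gamma} = L^{\Gamma} \otimes K$ for every parabolic subgroup $\Gamma$.

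We claim that $V^w = L^w \otimes K$ for all $w \in W$. If $p$ does not divide the order of $w$, this follows by averaging. If $W$ is a Weyl group and $p > 0$, choose $j$ with $p \mid jh+1$. By Haiman's formula \cite{Haiman} (see \cite[Section 1.3]{Fuss}), the element $w$ fixes exactly $(jh+1)^{\dim V_{\CC}^w}$ points of $Q/(jh+1)Q$. So $Q/(1-w)Q$ has no $p$-torsion, which gives the claim. There remain H$_3$ with $p=3$, and I$_2(m)$ with $m$ odd and $p=2$. An element of order divisible by $p$ then either has $-1$ as a power (in H$_3$), or is conjugate to a product of distinct simple reflections. In the first case it fixes only $0$. In the second, any vector it fixes is fixed by each factor, because the simple roots are independent in $V$.

By the claim, $w \in W_v$ implies $W(w) \subseteq W_v$. Hence $W_v$ is generated by reflections. A Coxeter element $w$ of $W_v$ has the same fixed space in $V_{\CC}$ as $W_v$, so $W_v = W(w)$ is parabolic.

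Let $\Gamma \leq W$ be the pointwise stabilizer of $V^H$. It is the stabilizer of a general point of $V^H$, hence parabolic. It is normalized by $H$ and contains $H \cap W$, so $H$ acts on $L^{\Gamma}$ through a group of order not divisible by $p$. Averaging gives $V^H = (L^{\Gamma})^H \otimes K$, so $\dim V^H \leq \dim V_{\CC}^H$. The reverse inequality holds because $L^H$ is a direct summand of $L$.
\end{proof}

\section{Definitions and Main Theorems}

Let $M$ be the space of $W$-equivariant polynomial maps $V \to V$ which are homogeneous of degree $q$. We call $\Theta \in M$ an {\sf hsop} if $\Theta^{-1}(0) = \{0\}$. Over $\CC$ this is an hsop carrying $V^*$ together with a compatible basis of $V^*$, as in \cite{Fuss}. By B\'ezout's theorem, the fixed locus $V^{\Theta}$ of an hsop has $q^n$ points counted with multiplicity. A fixed point $v$ is {\sf simple}, that is, of multiplicity one, exactly when $1$ is not an eigenvalue of $d\Theta_v$. An hsop is {\sf reduced} if all its fixed points are simple.

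Euler's identity gives $d\Theta_v(v) = qv$ at a fixed point. If $p \mid kh$, it follows that no nonzero fixed point is simple, so there is no reduced hsop, whatever model of $V$ is used. {\bf From now on we assume $p \nmid kh$.} Then $G$ acts on $V$ and on $V^{\Theta}$, and $q \neq 1$ in $K$.

\begin{theorem}
\label{main}
Exclude the following two situations:
\begin{enumerate}
\item $W = \symm_h$ with $h \geq 5$, $k = 1$, and $0 < p < h$;
\item $(W,p)$ is one of $(\mathrm H_3,3)$, $(\mathrm E_6,5)$, $(\mathrm E_7,5)$, $(\mathrm E_7,7)$, $(\mathrm E_8,7)$, and $k < |W|$.
\end{enumerate}
Then the reduced hsops form a nonempty Zariski open subset of $M$, and each of them satisfies $V^{\Theta} \cong \PNC$ as $W \times \ZZ_{kh}$-sets.
\end{theorem}

The next two theorems have no excluded cases.

\begin{theorem}
\label{every}
For {\bf every} hsop $\Theta \in M$ there is a $W \times \ZZ_{kh}$-equivariant surjection $\PNC \to V^{\Theta}$ whose fiber over each point $v$ has size equal to the multiplicity of $v$.
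\end{theorem}

\begin{example}
Multiplicities do occur, even over $\CC$. In type B$_2$ with $k=2$, the map
\[
\Theta(x,y) = \big(x(x^8+x^6y^2+y^8),\ y(x^8+x^2y^6+y^8)\big)
\]
is an hsop whose fixed point $(1,0)$ is not simple.
\end{example}

If $q$ is a power of $p$, the image of $\ZZ[\omega]$ in $K$ is $\FF_q$, and $\omega$ generates $\FF_q^{\times}$. The $\FF_q$-span $V(\FF_q)$ of the simple roots is then $G$-stable.

\begin{theorem}
\label{finite}
If $q = kh+1$ is a prime power, then $\PNC \cong V(\FF_q)$ as $W \times \ZZ_{kh}$-sets. If $q$ is not a prime power, then $\PNC$ has no group structure preserved by $W \times \ZZ_{kh}$.
\end{theorem}

\section{An explicit hsop}

In this section we assume that $p \nmid k|W|$. By inspection of the classification $n!$ divides $|W|$, so $n!$ is invertible in $K$.

\subsection{The construction}
By Chevalley's theorem, averaging, and Nakayama's lemma, there are invariants $f_1, \dots, f_n$ over $\OOO$, of degrees $d_1, \dots, d_n$, which freely generate the invariant rings over $\OOO$, $\CC$, and $K$. Their Jacobian is a constant times $\prod_{\alpha > 0} \langle \alpha, x \rangle$. The constant is a unit, because $K(V)$ is separable over $K(V)^W$. We identify $V/W$ with $K^n$ through $f = (f_1, \dots, f_n)$ and write $\mathbf{e}$ for the last coordinate vector.

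Let $B$ be the matrix $(\langle \nabla f_i, \nabla f_j \rangle)$. Its determinant has degree $nh$ and vanishes exactly on the reflecting hyperplanes. Its entries have degree less than $2h$, so $B = f_n \eta + B_0$, where $\eta$ and $B_0$ involve only $f_1, \dots, f_{n-1}$. The coefficient $\det \eta$ of $f_n^n$ in $\det B$ is a constant.

By Lemma~\ref{reduction}, there is a vector $v_{\infty} \in V$ with trivial stabilizer and $c v_{\infty} = \zeta v_{\infty}$. The invariants $f_1, \dots, f_{n-1}$ vanish at $v_{\infty}$ and $\det B$ does not, so $\det \eta$ is a unit. We scale $v_{\infty}$ so that $f(v_{\infty}) = -\mathbf{e}$. Put
\[
U = B\eta^{-1} = f_n I + B_0 \eta^{-1}, \qquad \Delta = \det U.
\]
The eigenvalues $u_1, \dots, u_n$ of $U$ at a point $b \in V/W$ are the roots of $z \mapsto \Delta(b - z\mathbf{e})$. Let $\Lambda: V \to \operatorname{Sym}^n K \cong K^n$ send $v$ to this multiset for $b = f(v)$. This is a form of the Lyashko--Looijenga map. Finally, let $\epsilon$ be the column vector $(d_i f_i)$ and define
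\begin{equation}
\Theta_k = \sum_{i=1}^n (\eta^{-1} U^{k-1} \epsilon)_i \, \nabla f_i.
\end{equation}
The $(i,j)$ entries of $U$ and $\eta^{-1}$ have degrees $h + d_i - d_j$ and $h+2-d_i-d_j$, so $\Theta_k \in M$. We view self-maps of $V$ as vector fields, and write $x$ for the identity map.

\begin{lemma}
\label{related}
We have $d\Lambda(\Theta_k) = h \sum_i u_i^{k+1} \partial_{u_i}$ and $d\Lambda(x) = h \sum_i u_i \partial_{u_i}$.
\end{lemma}

\begin{proof}
These are polynomial identities over $\OOO$, so we may check them over $\CC$ at a general point $b$. Since $\Delta$ is squarefree in $\CC[V]^W$, the eigenvalues at $b$ are simple. Each is locally a function $u = f_n - r(f_1, \dots, f_{n-1})$, homogeneous of degree $h$. This gives the second identity, in the form $du \cdot \epsilon = hu$.

The fields $\nabla f_j$ are tangent to the reflecting hyperplanes, so the columns of $U$ are tangent to $\{\Delta = 0\}$. The covector $du$ does not depend on $f_n$, and it is conormal to $\{\Delta = 0\}$ at $b - u\mathbf{e}$. Hence $du \cdot (U(b) - uI) = 0$. Since $df(\Theta_k) = U^k \epsilon$, we get $du \cdot df(\Theta_k) = hu^{k+1}$.
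\end{proof}

\begin{lemma}
\label{LLfinite}
We have $\Lambda^{-1}(0) = \{0\}$. Hence $\Lambda$ is finite.
\end{lemma}

\begin{proof}
Suppose $\Lambda(v) = 0$ and let $b = f(v)$. Then $f$ is an \'etale $W$-cover over $\{b - z\mathbf{e} : z \neq 0\}$. Since $p \nmid |W|$, this cover of the punctured line becomes trivial after the substitution $z = t^{|W|}$. So there is a Laurent polynomial $y(t)$ with values in $V$ and $f(y(t)) = b - t^{|W|}\mathbf{e}$. It is a polynomial because $f$ is finite.

Its leading coefficient $y_{\infty}$ is a zero of $f_1, \dots, f_{n-1}$, and therefore not of $f_n$. So $\deg y = |W|/h$ and $y_{\infty} \in Wv_{\infty}$. Choose $\xi$ with $\xi^{|W|/h} = \zeta$. Then $y(\xi t) = w\,y(t)$ for some $w \in W$, and $w y_{\infty} = \zeta y_{\infty}$. Thus $w$ is conjugate to $c$. As $w$ fixes $y(0) \in Wv$, we get $v = 0$. Finiteness follows by homogeneity.
\end{proof}

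\begin{lemma}
\label{lifting}
Let $F: K^n \to K^n$ be finite, and let $\Psi$ and $D$ be polynomial vector fields with $dF(\Psi) = D \circ F$. If $\Psi(v) = 0$ and $F(v)$ is a simple zero of $D$, then $v$ is a simple zero of $\Psi$.
\end{lemma}

\begin{proof}
Work in the local ring at $v$, with maximal ideal $\mathfrak{m}$. The components of $D \circ F$ and of $F - F(v)$ generate the same $\mathfrak{m}$-primary ideal $I$. It lies in the ideal $J$ generated by the components of $\Psi$, with transition matrix $dF$. We use two standard facts, valid in every characteristic. For nested zero-dimensional complete intersections, $J = (I : \det dF)$ by Wiebe's lemma \cite[Appendix E]{Kunz}. The Jacobian determinant of a zero-dimensional complete intersection lies in its socle \cite{SS}, so $\mathfrak{m} \det dF \subseteq I$. Therefore $J = \mathfrak{m}$.
\end{proof}

\begin{proposition}
\label{explicit}
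The map $\Theta_k$ is a reduced hsop. Over $\CC$, its fixed points are the $v$ for which $\Lambda(v)$ is supported on the roots of $\varphi(z) = z^{k+1} - z$.
\end{proposition}

\begin{proof}
The first $n$ power sums are coordinates on $\operatorname{Sym}^n K$. By Vandermonde's determinant, a field $\sum \psi(u_i)\partial_{u_i}$ therefore vanishes exactly at the multisets of roots of $\psi$. Taking $\psi = z^{k+1}$, Lemmas~\ref{related} and \ref{LLfinite} show that $\Theta_k$ is an hsop.

Let $D = \sum \varphi(u_i) \partial_{u_i}$, and consider a zero of $D$ in which each root $z$ of $\varphi$ occurs $m_z$ times. The sums $\pi_{z,j} = \sum (u_i - z)^j$, taken over the $u_i$ specializing to $z$, are formal local coordinates for $1 \leq j \leq m_z$. They vanish to second order for $j > m_z$. Now $D\pi_{z,j}$ is $j\varphi'(z)\pi_{z,j}$ plus a combination of the $\pi_{z,j'}$ with $j' > j$, and $j \varphi'(z) \neq 0$. So all zeros of $D$ are simple. By Lemma~\ref{lifting}, so are all zeros of $\Theta_k - x$.

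A fixed point of $\Theta_k$ lies over a zero of $D$. Conversely, over $\CC$, the flow line of $\Theta_k - x$ through a point over a zero of $D$ stays in a finite fiber of $\Lambda$, so it is constant.
\end{proof}

\subsection{Labeling the fixed points}
In this subsection $K = \CC$. For $b \in V/W$, the curve $C_b = f^{-1}(b - \CC\mathbf{e})$ is a $W$-cover of the $z$-line, branched over the eigenvalues of $U(b)$. By the inverse function theorem at $v_{\infty}$, there is a unique holomorphic germ $y_b(\tau) = \tau v_{\infty} + O(1)$ at $\tau = \infty$ with $f(y_b(\tau)) = b - \tau^h \mathbf{e}$. Uniqueness gives
\begin{equation}
\label{germ}
y_b(\zeta\tau) = c\, y_b(\tau), \qquad y_{\omega \cdot b}(\omega\tau) = \omega\, y_b(\tau),
\end{equation}
where $\omega \cdot f(v) = f(\omega v)$. Fix a large $\tau_0$. The {\sf monodromy} of a loop based at $\tau_0^h$ is the $w \in W$ such that its lift from $y_b(\tau_0)$ ends at $w\,y_b(\tau_0)$. This is multiplicative when loops are composed from left to right. The clockwise circle $\gamma_{\infty}$ through $\tau_0^h$, centered at $0$, has monodromy $c$.

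\begin{theorem}[{Bessis \cite[Theorem 7.20]{Bessis}; see also \cite{DouLL}}]
\label{trivialization}
Let $z_0, \dots, z_k$ be distinct points inside $\gamma_{\infty}$, and let $\gamma_0, \dots, \gamma_k$ be a distinguished system of clockwise loops around them with $\gamma_0 \cdots \gamma_k = \gamma_{\infty}$. Taking monodromies is a bijection from the set of $b$ whose eigenvalues all lie in $\{z_0, \dots, z_k\}$ to $NC_k(W)$. The reflection length of the $j$th factor is the multiplicity of $z_j$.
\end{theorem}

Bessis uses one particular system of counterclockwise loops. The form above follows by applying his statement to $c^{-1}$, inverting, and using Hurwitz moves.

\begin{proposition}
\label{labeling}
Over $\CC$, there is a $G$-equivariant bijection $\PNC \to V^{\Theta_k}$.
\end{proposition}

\begin{proof}
Take $z_0 = 0$ and $z_j = e^{2\pi i j/k}$ for $1 \leq j \leq k$, and give the base point argument $\pi/k$. Let $\beta_0$ be the radial path to $0$. For $j \geq 1$, let $\beta_j$ run counterclockwise along the large circle to argument $2\pi j/k$ and then radially to $z_j$. The corresponding clockwise loops satisfy $\gamma_0 \cdots \gamma_k = \gamma_{\infty}$. By Proposition~\ref{explicit} and Theorem~\ref{trivialization}, the $W$-orbits $b$ in $V^{\Theta_k}$ correspond to the tuples $(w_0, \dots, w_k) \in NC_k(W)$.

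Let $v_b$ be the endpoint of the lift of $\beta_0$. It lies in the orbit $b$ and is fixed by $w_0$. The gradients $\nabla f_i(v_b)$ are fixed by $W_{v_b}$, so the rank of $W_{v_b}$ is at most the corank of $U(b)$. This is at most the multiplicity $\ell_T(w_0)$ of the eigenvalue $0$. Hence $W_{v_b} = W(w_0)$, and
\[
[w; w_0, \dots, w_k] \mapsto w v_b
\]
is a $W$-equivariant bijection.

Multiplication by $\omega$ carries $C_b$ to $C_{\omega \cdot b}$ and rotates the $z$-line by $2\pi/k$. By \eqref{germ}, the data of $\omega \cdot b$ can be computed on $C_b$ using new paths: first follow the large circle clockwise through the angle $2\pi/k$, and then follow $e^{-2\pi i/k}\beta_j$. The new loops are $\gamma'_j = \gamma_{j-1}$ for $j \geq 2$, and $\gamma'_1 = \gamma_{\infty} \gamma_k \gamma_{\infty}^{-1}$, which has monodromy $a = cw_kc^{-1}$. The new path to $0$ is homotopic to $\gamma'_1\beta_0$. So $\omega \cdot b$ has the tuple $(aw_0a^{-1}, a, w_1, \dots, w_{k-1})$, and $v_{\omega \cdot b} = \omega a v_b$. Thus $\omega\, w v_b = wa^{-1} v_{\omega \cdot b}$, in agreement with \eqref{rotation}.
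\end{proof}

\begin{corollary}
\label{marks}
Every subgroup $H \leq G$ fixes exactly $q^{\dim V_{\CC}^H}$ elements of $\PNC$.
\end{corollary}

\begin{proof}
The map $\Theta_k$ commutes with $G$, so it restricts to a self-map of $V_{\CC}^H$. The restriction vanishes only at $0$ and has simple fixed points. Apply B\'ezout's theorem.
\end{proof}

\section{Arbitrary hsops}

We return to the sole assumption $p \nmid kh$.

\subsection{Proof of Theorem~\ref{every}}
We smooth $V^{\Theta}$ equivariantly, allowing terms of high degree. Let $\mathcal{N}$ be the space of $G$-equivariant polynomial maps $V \to V$ of degree at most $3|G|^2$. It contains $\Theta - x$. We claim that a generic member of $\mathcal{N}$ has only simple zeros.

Let $v$ have stabilizer $H \leq G$. Choose a polynomial of degree less than $|G|$ which is $1$ at $v$ and $0$ on the rest of $Gv$. Let $\phi_1$ be the product of its $H$-translates, and put $\phi = 3\phi_1^2 - 2\phi_1^3$. Then $\phi$ is $H$-invariant, has the same values on $Gv$, and has zero differential there. For $a \in V^H$ and $\lambda \in K$, the sum of the translates of $\phi \cdot (a + \lambda(x - v))$ over $G/H$ lies in $\mathcal{N}$. At $v$ it has value $a$ and derivative $\lambda \cdot \id$.

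The points with stabilizer $H$ form an open subset of $V^H$. By the last paragraph, the pairs $(\Psi, v)$ with $v$ in this subset and $\Psi(v) = 0$ form a vector bundle of total dimension $\dim \mathcal{N}$. The pairs for which $v$ is not a simple zero form a proper closed subset, which cannot dominate $\mathcal{N}$. This proves the claim.

We may therefore choose $\Psi \in \mathcal{N}$ so that $\Psi_t = \Theta - x + t\Psi$ has only simple zeros over the algebraic closure of $K((t))$. For $v \in V^{\Theta}$, the complete intersection $K[[t, x-v]]/(\Psi_t)$ is free over $K[[t]]$, of rank equal to the multiplicity of $v$. That multiplicity is thus the number of zeros of $\Psi_t$ specializing to $v$. As $v$ varies, these zeros form a $G$-set $Z$ with an equivariant surjection onto $V^{\Theta}$.

The same reasoning applies on $V^H$ for any $H \leq G$, and B\'ezout's theorem gives $|Z^H| = q^{\dim V^H}$. By Lemma~\ref{reduction} and Corollary~\ref{marks}, every subgroup of $G$ has as many fixed points on $Z$ as on $\PNC$. By Burnside's theorem on marks, $Z \cong \PNC$. \qed

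\subsection{A criterion for the existence of reduced hsops}
For $v \in V$, put $M(v) = \{\Theta(v) : \Theta \in M\}$. Call $v$ {\sf flexible} if either $v \notin M(v)$, or $v$ is a simple fixed point of some $\Theta \in M$. This $\Theta$ need not be an hsop. Both $M(v)$ and flexibility are unchanged by scaling $v$.

\begin{lemma}
\label{criterion}
Suppose that for every irreducible closed cone $Y \neq \{0\}$ in $V$, a general $v \in Y$ satisfies $\dim M(v) \geq \dim Y$, and is flexible if equality holds. Then a generic $\Theta \in M$ is a reduced hsop.
\end{lemma}

\begin{proof}
By Noetherian induction, $V \setminus \{0\}$ is a finite union of irreducible locally closed cones $Y$ on which $\dim M(v)$ is constant and the hypothesis holds at every point. The pairs $(\Theta, v) \in M \times Y$ with $\Theta(v) = 0$ form a set of dimension at most $\dim M$. It is stable under scaling $v$, so it does not dominate $M$.

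For fixed $v \in Y$, the solutions of $\Theta(v) = v$, if any, form an affine space of dimension $\dim M - \dim M(v)$. By the strict inequality or by flexibility, those for which $v$ is not simple form a set of dimension less than $\dim M - \dim Y$. So these pairs do not dominate $M$ either.
\end{proof}

\section{Types other than A}

\begin{proposition}
\label{monomial}
A reduced hsop exists in rank one and in types BCDI.
\end{proposition}

\begin{proof}
The choice made in \cite{Fuss} still works. In rank one and types BCD we have $p \neq 2$, and $W$ acts by signed permutations. In type I we diagonalize $c$. In each case $W$ acts by monomial matrices whose nonzero entries are $h$th roots of unity. So $(x_1^q, \dots, x_n^q)$ is an hsop, and it has $q^n$ distinct fixed points.
\end{proof}

In types EFH, the pairs $(W,p)$ with $p \mid |W|$ and $p \nmid h$ are the five listed in Theorem~\ref{main}.

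\begin{proposition}
\label{exceptional}
For these five pairs, a reduced hsop exists when $k \geq |W|$.
\end{proposition}

\begin{proof}
We verify Lemma~\ref{criterion}. Here $p$ and $q$ are odd, and $q > p|W|$ because $p < h$. Let $v \in Y$ be general. Let $N \leq W$ be the stabilizer of the line $Kv$, and let $\chi$ be its character on that line. The quotient $N/W_v$ has order prime to $p$. Writing $V_{\chi}$ for the $\chi$-eigenspace of $N$, we have $Y \subseteq V_{\chi}$ and $M(v) \subseteq V_{\chi^q}$.

For each other line in the orbit of $Kv$, choose a linear form vanishing on it but not on $v$. Multiply all $N$-translates of these forms, take the $p$th power, and normalize. We obtain an $N$-invariant $\phi$ with $\phi(v) = 1$ and $d\phi = 0$ which vanishes on the other lines. Its degree is a multiple of $p|N|$ smaller than $p|W|$. Put $j = q - \deg \phi$. If $\Psi$ is $N$-equivariant and homogeneous of degree $j$, then the sum of the translates of $\phi\Psi$ over $W/N$ lies in $M$, and has the same value and derivative at $v$ as $\Psi$. Let $X = V^{W_v}$.

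\smallskip\noindent
{\bf Case 1: $v \notin X^{\perp}$.}
The action of $N$ on $X$ is diagonalizable. Pairing with a suitable eigenvector gives a linear form $\lambda$ with $\lambda(v) = 1$ and $\lambda(wx) = \chi(w)\lambda(x)$ for $w \in N$. The maps $\Psi = \lambda^j a$ with $a \in V_{\chi^q}$ show that $M(v) = V_{\chi^q}$. Over $\CC$, the hsop $\Theta_k$ maps the $\chi$-eigenspace finitely to the $\chi^q$-eigenspace. So Lemma~\ref{reduction} gives $\dim M(v) \geq \dim V_{\chi} \geq \dim Y$. If $v \in M(v)$, take $a = v$. The derivative then has only the eigenvalues $q$ and $0$, so $v$ is flexible.

\smallskip\noindent
{\bf Case 2: $v \in X^{\perp}$.}
Now $v$ lies in the radical of the span of the roots of $W_v$. The only possible component of $W_v$ whose Cartan determinant vanishes in $K$ is A$_{p-1}$, and it occurs at most once since $2(p-1) > n$. Let $\alpha_1, \dots, \alpha_{p-1}$ be its simple roots, let $R$ be their span, and scale the form so that $\langle \alpha_i, \alpha_i \rangle = 2$. We may take $v = \sum i\alpha_i$. There are finitely many such lines, so $Y = Kv$. The group $N$ acts on this root subsystem through $\pm\symm_p$, so $\chi^2 = 1$ and $\chi^j = \chi$.

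Choose $\varepsilon_1 \in V$ with $\langle \varepsilon_1, \alpha_1 \rangle = 1$ and orthogonal to the other simple roots of $W_v$, and put $\varepsilon_{i+1} = \varepsilon_i - \alpha_i$. Then $W_v$ permutes $\varepsilon_1, \dots, \varepsilon_p$, their sum is $v$, and $\langle \varepsilon_i, v \rangle = 1$. So $\sum \langle \varepsilon_i, x \rangle^j \varepsilon_i$ is $W_v$-equivariant and fixes $v$. Its derivative there is $qT$, where $T$ is self-adjoint, is the identity on $R$, and maps $R^{\perp}$ into $R$. Averaging over $N/W_v$ preserves all these properties and produces an $N$-equivariant $\Psi$. Such a $T$ acts as $1$ on $R$ and as $0$ on $(R + R^{\perp})/R$. It acts as $1$ on $V/(R+R^{\perp})$, which is dual to $R \cap R^{\perp}$. Thus $v \in M(v)$ and $v$ is flexible.
\end{proof}

\section{Type A}

\begin{proposition}
\label{typeA}
If $W = \symm_h$ and $k \geq 2$, a reduced hsop exists.
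\end{proposition}

Since A$_2$ = I$_2(3)$ and A$_3$ = D$_3$, we may assume $h \geq 5$, and by Proposition~\ref{explicit} we may assume $p > 0$. We again verify Lemma~\ref{criterion}. Fix an irreducible cone $Y$ of dimension $m \geq 1$ and a general point $v \in Y$.

\subsection{Evaluation at a general point}
We identify $V = \{x \in K^h : \sum x_i = 0\}$ with $K^h/K(1, \dots, 1)$, and multiply vectors coordinatewise. Define invariants $e_j$ by $\prod_i (t - x_i) = \sum_j e_j(x) t^{h-j}$, and let $P(t)$ be this polynomial at $x = v$. Let $S \ni 0$ be the additive monoid generated by the $j$ with $e_j(v) \neq 0$.

For $s \in S$, choose a polynomial $g_s$ in the $e_j$, homogeneous of degree $s$ on $V$, with $g_s(v) = 1$. Any polynomial $F(t) = \sum_{s \in S} c_s t^{q-s}$ then gives a map $\Theta = \sum c_s g_s x^{q-s} \in M$, with
\begin{equation}
\label{derivative}
\Theta(v) = F(v), \qquad d\Theta_v(\delta) = F'(v)\,\delta + \sum_s c_s\, dg_s(\delta)\, v^{q-s}.
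\end{equation}
A {\sf block} is a maximal set of positions on which $v$ is constant. Let $X \subseteq V$ be the space of vectors constant on blocks. By \eqref{derivative}, $d\Theta_v$ preserves $X$, and its eigenvalues on $V/X$ are among the $F'(v_i)$. We also have
\begin{equation}
\label{logarithm}
\frac{\sum_j de_j(\delta)\, t^{h-j}}{P(t)} = -\sum_i \frac{\delta_i}{t - v_i}.
\end{equation}
Call a block {\sf wild} if $p$ divides its size, and {\sf tame} otherwise. By \eqref{logarithm}, every $dg_s$ vanishes on the indicator vector of a wild block. That vector is therefore an eigenvector of $d\Theta_v$, with eigenvalue $F'(v_i)$ for $i$ in the block.

Let $d = \gcd S$, and let $\mu$ be the group of $d$th roots of unity in $K$. It permutes the nonzero roots of $P$, preserving multiplicities. Let $r$ be the number of orbits. In the algebra of functions on the set of nonzero roots, put
\[
\FFF = \operatorname{span}\{t^{-s} : s \in S,\ s \leq h\},
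\]
and let $\FFF^j$ be the span of all $j$-fold products. The map $(e_2, \dots, e_h)$ is finite, so $|S \cap [1,h]| \geq m$. Some $m$ coordinates are algebraically independent on $Y$, so a generalized Vandermonde determinant in them is nonzero at $v$. Hence $\dim \FFF \geq m$, and each $t^{-s}$ with $s > 0$ takes at least $m$ values. The space $\FFF$ contains $1$, consists of $\mu$-invariant functions, and separates the $\mu$-orbits. Consequently $r \geq m$, and
\begin{equation}
\label{growth}
\text{the chain } \FFF \subseteq \FFF^2 \subseteq \cdots \text{ increases strictly until it reaches dimension } r.
\end{equation}
Evaluation at $v$ maps $t^q\FFF^k$ into $M(v)$, where functions are given the value $0$ at $t = 0$.

\subsection{The case where $P(0) = 0$ or $\mu \neq 1$}
Here the evaluation map is injective on $t^q\FFF^2$. This is clear if $0$ is a root. Otherwise $h \in S$, so $d \mid h$. The functions in $t^q\FFF^2$ then have weight one under $\mu$, so none is a nonzero constant. By \eqref{growth}, $\dim M(v) \geq \min(r, m+1) \geq m$.

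Suppose that $\dim M(v) = m$ and $v \in M(v)$. Then $r = m$, and $M(v)$ is the image of $t^q\FFF^2$. The argument just given also applies to $Kt + t^q\FFF^2$, so $t \in t^q\FFF^2$. In particular $|\mu|$ divides $kh$. Write
\[
P = t^{b_0} \prod_{i=1}^{r} (t^{|\mu|} - y_i)^{b_i}.
\]
Since $r = m$, the $y_i$ are general. If $p^{\nu}$ is the largest power of $p$ dividing $b_1, \dots, b_r$, it follows that $d = |\mu| p^{\nu}$ and $e_d(v) \neq 0$. We take $g_{dj} = g_d^j$.

Suppose $p \mid d$. As $t \in t^q\FFF^2$, there is an $F = \sum_j c_{dj} t^{q-dj}$ with $F(0) = 0$ and $F(v_i) = v_i$ for all $i$. It satisfies $tF' = qF$, and $F'(0) = 0$ because $d \nmid kh$. So every $F'(v_i)$ is $q$ or $0$. All blocks with nonzero value are wild and the zero block is tame, so $X$ is spanned by indicator vectors of wild blocks. The eigenvalues of $d\Theta_v$ are therefore among $q$ and $0$.

Suppose $p \nmid d$. Then $d = |\mu|$ divides $kh$, and $2r \leq kh/d$. By Hermite interpolation there is an $F = t\psi(t^d)$ with $\deg \psi \leq 2r$ such that $F(v_i) = v_i$ and $F'(v_i) = q$ for all $i$. The last sum in \eqref{derivative} is $dg_d(\delta)$ times $(qF - tF')(v)/d$, which is zero. So $d\Theta_v = q \cdot \id$. In both cases $v$ is flexible.

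\subsection{The case where $P(0) \neq 0$ and $\mu = 1$}
Now $d$ divides $h$, so $d = 1$. The number of blocks is $r$, and $m \leq \dim X = r-1$. By \eqref{growth},
\[
\dim M(v) \geq \dim (K \cdot 1 + t^q \FFF^k) - 1 \geq m.
\]

\begin{lemma}
If $\dim M(v) = m$, then $Y = X$.
\end{lemma}

\begin{proof}
Otherwise $r \geq m+2$, while $\dim(K \cdot 1 + t^q\FFF^k) = m+1$. By \eqref{growth} this forces $k = 2$, $\dim \FFF = m$, and $\dim \FFF^2 = m+1$. Let $a$ be the least positive element of $S$.

Suppose $2a \leq h$, so that $z = t^{-a}$ and $z^2$ lie in $\FFF$. If $z\FFF \subseteq \FFF$, then $\FFF$ contains the algebra $K[z]$, of dimension at least $m$. This gives $\FFF = K[z] = \FFF^2$, which is false. So $\FFF^2 = \FFF + z\FFF$. But then $\FFF^3 = \FFF^2 + z\FFF + z^2\FFF = \FFF^2$, contradicting \eqref{growth}.

Suppose $2a > h$, and put $b = h - a$. The set $E = \{h - s : s \in S,\ 0 < s \leq h\}$ lies in $[0,b]$ and contains $0$ and $b$. Also $b > 0$, because $d = 1$. The polynomial $hP - tP'$ is nonzero, has degree at most $b$, and is divisible by $\gcd(P, P')$. Hence $r \geq h - b > b$. The functions $t^j$ with $j \in E$ are therefore independent elements of $t^h\FFF$. So $|E| = m$, and in particular $m \geq 2$.

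It follows that the coefficients $e_s$ with $s \in S \cap [1,h]$ are algebraically independent on $Y$. As they include the constant term, $P$ has $h$ distinct roots. The space $K \cdot 1 + t^q\FFF^2$ contains $1$ and the powers $t^{1+j}$ with $j \in E + E$. These are at least $2m$ distinct powers, of exponent at most $2b+1 \leq h$, so the only possible linear relation among them is $P$. For $m \geq 3$ they span a space of dimension at least $2m - 1 \geq m+2$. For $m = 2$ the exponents are $0, 1, b+1, 2b+1$. These include both $b$ and $h$ only if $h = 3$, so the span has dimension $4$. Either way we have a contradiction.
\end{proof}

It remains to show that $v$ is flexible when $Y = X$. There are at least two tame blocks, because $p \nmid h$, $\sum v_i = 0$, and no $v_i$ is zero. By \eqref{logarithm} we have $de_2(\delta) = -\sum v_i\delta_i$ and $de_3(\delta) = -\sum v_i^2\delta_i$. Vandermonde's determinant shows that $de_2$ is nonzero on $X$, and so is $de_3$ if there are at least three tame blocks. Since $v$ is general in $X$, we get $e_2(v) \neq 0$, and in the latter case $e_3(v) \neq 0$.

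\smallskip\noindent
{\bf Case 1: there are exactly two tame blocks.}
Then $p$ is odd, since $p \nmid h$. Take $F = t + t^q\prod_y (1 - yt^{-2})$, where $y$ runs over the distinct values of $v_i^2$. This is allowed because $2$ and $kh$ lie in $S$ and $2h < q$. Each $v_i$ is a simple root of $F - t$. The space $X$ is spanned by $v$, which has eigenvalue $q$, and the indicator vectors of the wild blocks. So $1$ is not an eigenvalue of $d\Theta_v$.

\smallskip\noindent
{\bf Case 2: there are at least three tame blocks.}
Now $S$ contains every $s \geq 2$, and we take each $g_s$ to be a monomial in $g_2$ and $g_3$. At $v$, put $\sigma = dg_3 - dg_2$ and $\kappa = 3\,dg_2 - 2\,dg_3$. Then $dg_2 = 2\sigma + \kappa$ and $dg_3 = 3\sigma + \kappa$, so $dg_s \in s\sigma + K\kappa$. Choose $F$ of degree at most $2r - 1 \leq q-2$ with $F(v_i) = v_i$ and $F'(v_i) = q$. Since $(qF - tF')(v) = 0$, equation \eqref{derivative} becomes
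\[
d\Theta_v(\delta) = q\delta + \kappa(\delta) \sum_{j=1}^{r-1} \lambda_j v^j
\]
for some scalars $\lambda_j$. If $r \leq q-7$, subtract $(g_2^3 - g_3^2)\sum_j \lambda_j\, g_{q-6-j}\, x^j$ from $\Theta$. The result fixes $v$ and has derivative $q \cdot \id$.

The inequality $r \leq q - 7$ fails only when $k = 2$ and $r = h = 5$. In that case take
\[
\Theta = g_2^5\, x + (g_2^3 - g_3^2)g_3\, x^2 + (e_4 - e_4(v)g_2^2)g_2^2\, x^3 + (e_5 - e_5(v)g_2g_3)g_2\, x^4.
\]
It fixes $v$. In the basis $v, v^2, v^3, v^4$ of $V$, the components of $d\Theta_v - \id$ are the differentials of the four coefficients. These are independent, because $de_2, \dots, de_5$ are independent at $v$ and $p \nmid 10$. This completes the proof of Proposition~\ref{typeA}. \qed

\begin{proof}[Proof of Theorem~\ref{main}]
The hsops form an open subset of $M$, over which the fixed schemes form a finite flat family. So the reduced hsops form an open set. It is nonempty by Propositions~\ref{explicit}, \ref{monomial}, \ref{exceptional}, and \ref{typeA}. For a reduced hsop, the surjection of Theorem~\ref{every} is a bijection.
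\end{proof}

\section{Nonnesting analogs}

\begin{proof}[Proof of Theorem~\ref{finite}]
Let $q$ be a power of $p$. In the basis of simple roots, $W$ acts by matrices over $\FF_q$. So the Frobenius map $(x_1^q, \dots, x_n^q)$ is a reduced hsop, with fixed locus $V(\FF_q)$. Apply Theorem~\ref{every}.

Conversely, suppose that $\PNC$ has a group structure preserved by $G$, and identify it with $V_{\CC}^{\Theta_k}$. The points fixed by a maximal proper parabolic subgroup form a subgroup. They lie on a line, and consist of $0$ and a single $\ZZ_{kh}$-orbit of size $q-1$. So the nonidentity elements of this subgroup all have the same order, necessarily a prime, and $q$ is a power of that prime.
\end{proof}

Now let $W$ be the Weyl group of a root system $\Phi$. By \cite[Section 9]{Fuss}, the nonnesting parking space $\Park^{NN}_{\Phi}(k)$ is isomorphic to $Q/qQ$ as a $W$-set.

\begin{corollary}
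\label{nonnesting}
If $q = kh+1$ is prime and $g$ acts on $Q/qQ$ as multiplication by any primitive root modulo $q$, then $Q/qQ \cong \PNC$ as $W \times \ZZ_{kh}$-sets. If $q$ is composite, no action of $g$ by an additive map has this property.
\end{corollary}

\begin{proof}
For $q$ prime we have $V(\FF_q) = Q/qQ$, and the reduction map can be chosen to send $\omega$ to any primitive root. For the converse, the subgroup of order $q$ in the last proof contains the class of a primitive lattice vector, which has order $q$. So $q$ must be prime.
\end{proof}

By Dirichlet's theorem, this solves \cite[Problem 10.2]{Fuss} for infinitely many $k$ in each type. It includes $k=1$ for every exceptional Weyl group, since $h+1$ equals $7, 13, 13, 19, 31$ in types G$_2$, F$_4$, E$_6$, E$_7$, E$_8$. Types H$_3$ and H$_4$ have no root lattice, but for $k=1$ Theorem~\ref{finite} provides the substitutes $\FF_{11}^3$ and $\FF_{31}^4$.

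\section{Open problems}

We expect the condition $p \nmid kh$ to be sufficient in all cases, but we have not proved this.

\begin{problem}
Decide whether a reduced hsop exists in the two situations excluded from Theorem~\ref{main}.
\end{problem}

By Theorem~\ref{every}, existence is the only issue. The Frobenius map settles it when $kh+1$ is a power of $p$.

\begin{problem}
When $kh+1$ is composite, find a uniform explicit action of $\ZZ_{kh}$ on $Q/(kh+1)Q$ which makes it isomorphic to $\PNC$.
\end{problem}

Corollary~\ref{nonnesting} shows that such an action cannot be additive.

\end{document}
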